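\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathscr H}
\newcommand{\ri}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Range}{\operatorname{Range}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{$\blacksquare$\medskip}

\begin{document}

\title[Spectral subspaces under perturbation]{Spectral subspaces under bounded and relatively bounded perturbations: a solution of the subspace perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

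\begin{abstract}
Suppose that the spectrum of a self-adjoint operator consists of two parts at distance $d$, which may interlace in an arbitrary way. We prove that a perturbation $V$ with $\|V\|<d/2$ turns the corresponding spectral subspaces by an angle of at most $\pi\|V\|/(2d)$, and that this bound is attained for every value of $\|V\|$. This solves the subspace perturbation problem of Kostrykin, Makarov and Motovilov. The same bound holds for dissipative and, more generally, for arbitrary bounded perturbations, and it has an analogue for relatively bounded perturbations. The main tool is a nonlinear version of Bohr's inequality. We also lower the constant in the Bhatia--Davis--McIntosh theorem on the eigenvalues of normal matrices from $2.90\ldots$ to $1.92$.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{\bf Introduction}
\label{In}

In a recent paper \cite{AP3} Aleksandrov and Peller estimated the differences $f(M)-f(L)$ for dissipative operators $L$ and $M$ such that $M-L$ is a relatively bounded perturbation of $L$. Like most results on functions of perturbed operators (see the survey \cite{AP2}), their estimates come from double operator integrals, and so they are linear in the perturbation. The oldest problem of this kind concerns functions that take only the values $0$ and $1$ on the spectrum, that is, spectral projections. For these functions the best linear estimate has long been known, but it does not answer the basic question about perturbations of finite size. We answer that question here.

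Let $A$ be a self-adjoint operator, not necessarily bounded, whose spectrum is the union of two nonempty closed sets:
\begin{equation}
\label{gap}
\spec A=\s\cup\Sigma,\qquad\dist(\s,\Sigma)\ge d>0.
\end{equation}
If $V$ is self-adjoint and $\|V\|<d/2$, the spectrum of $B=A+V$ still splits into two parts, one near $\s$ and one near $\Sigma$. Let $P$ and $Q$ be the spectral projections of $A$ and $B$ for the first part. The number $\theta=\arcsin\|P-Q\|$ is the {\it maximal angle} between their ranges. The {\it subspace perturbation problem}, posed by Kostrykin, Makarov and Motovilov \cite{KMM1}, asks whether $\theta<\pi/2$. In finite dimensions the question is whether a nonzero vector can pass from one spectral subspace into the opposite one before the two parts of the spectrum can meet.

If one of the two sets does not meet the convex hull of the other, the problem is solved by the $\sin2\theta$ theorem of Davis and Kahan \cite{DK}. For interlacing sets the main tool has been the inequality
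\begin{equation}
\label{lin}
\|E_A(\Delta_1)E_B(\Delta_2)\|\le\frac\pi2\cdot\frac{\|B-A\|}{\dist(\Delta_1,\Delta_2)}
\end{equation}
for the spectral measures $E_A$ and $E_B$, see \cite{BDM} and \cite{BDK}. McEachin \cite{Mc} showed that $\pi/2$ cannot be replaced by a smaller constant. With the help of \eqref{lin} it was proved that $\theta<\pi/2$ for $\|V\|<cd$, where $c=0.388\ldots$ in \cite{KMM1}, $c=0.432\ldots$ in \cite{MS}, $c=0.4541\ldots$ in \cite{AM}, and $c=0.4548\ldots$ in \cite{Se3}. The last value is the best one known to us.

The main result of this paper (Theorem \ref{main}) is the inequality
\begin{equation}
\label{glav}
\theta\le\frac\pi2\cdot\frac{\|V\|}d,\qquad\|V\|<\frac d2.
\end{equation}
Thus the problem has an affirmative answer, and the angle is in fact always less than $\pi/4$. For every value of $\|V\|/d$ in $[0,1/2)$ there is an example in which \eqref{glav} is an equality.

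We deduce \eqref{glav} from the sharp nonlinear form of \eqref{lin}:
\begin{equation}
\label{nonlin}
\|E_A(\Delta_1)E_B(\Delta_2)\|\le\sin\left(\frac\pi2\cdot\frac{\|B-A\|}{\dist(\Delta_1,\Delta_2)}\right),\qquad\|B-A\|\le\dist(\Delta_1,\Delta_2).
\end{equation}
For unit vectors $x$ and $y$ in the two spectral subspaces, the function $g(t)=\re(e^{\ri tA}x,e^{\ri tB}y)$ has no low frequencies. Inequality \eqref{lin} is Bohr's inequality applied to $g$. However, not only $g$ but also $\arcsin g$ is Lipschitz with constant $\|B-A\|$. In \S\,\ref{Bohr} we prove a version of Bohr's inequality that uses this fact, and in \S\,\ref{Prod} we obtain \eqref{nonlin}. A similar sine appears in the sharp operator Bernstein inequality of Aleksandrov and Peller, see \cite{AP2}.

In \S\,\ref{Diss} we show that \eqref{glav} holds for every bounded $V$, self-adjoint or not, and in particular for dissipative operators $A+V$. In \S\,\ref{Rel} we treat relatively bounded perturbations of positive operators.

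We also make progress on two related problems, without solving them. For off-diagonal perturbations it is conjectured that $\theta<\pi/2$ whenever $\|V\|<\frac{\sqrt3}2d=0.866\ldots d$, see \cite{KMM2}. In \S\,\ref{SPP} we extend the known range from $0.694\ldots d$ (see \cite{Se2}) to $0.792\ldots d$. In \S\,\ref{Norm} we prove that the eigenvalues of two normal matrices $N_1$ and $N_2$ can be paired so that paired eigenvalues differ by at most $1.92\,\|N_1-N_2\|$. The best constant previously known to us is $2.903\ldots$.

\section{\bf Angles between subspaces}
\label{Ang}

Hilbert spaces are complex and separable. For an orthogonal projection $P$ we put $P^\perp=I-P$. We use three standard facts, see \cite{DK} and \cite[Ch.~I, \S\,6.8]{Ka}. First, for orthogonal projections $P$ and $Q$,
\begin{equation}
\label{max}
\|P-Q\|=\max\big\{\|Q^\perp P\|,\|QP^\perp\|\big\}.
\end{equation}
Second, let $0\le\theta<\pi/2$. Then $\|P-Q\|\le\sin\theta$ if and only if $\Range Q$ is the graph $\{u+Xu:\,u\in\Range P\}$ of an operator $X:\Range P\to\Range P^\perp$ with $\|X\|\le\tan\theta$. Third, if $Q_1$ and $Q_2$ are the orthogonal projections onto the ranges of bounded idempotents $\Pi_1$ and $\Pi_2$, then
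\begin{equation}
\label{idem}
\|Q_1-Q_2\|\le\|\Pi_1-\Pi_2\|.
\end{equation}

The next lemma is the triangle inequality for maximal angles, see \cite{Br}.

\begin{lem}
\label{tri}
Let $P$, $R$ and $Q$ be orthogonal projections. If $\|P-R\|\le\sin\theta_1$ and $\|R-Q\|\le\sin\theta_2$, where $\theta_1,\theta_2\ge0$ and $\theta_1+\theta_2\le\pi/2$, then $\|P-Q\|\le\sin(\theta_1+\theta_2)$.
\end{lem}

\Pf Let $x\in\Range P$ and $y\in\Range Q^\perp$ be unit vectors. Then $\|R^\perp x\|=\sin a$ and $\|Ry\|=\sin b$ with $0\le a\le\theta_1$ and $0\le b\le\theta_2$. Hence
$$
|(x,y)|\le\|Rx\|\,\|Ry\|+\|R^\perp x\|\,\|R^\perp y\|=\sin(a+b)\le\sin(\theta_1+\theta_2).
$$
This bounds $\|Q^\perp P\|$, and $\|QP^\perp\|$ is bounded in the same way. \bl

The following lemma is a form of the Mandelstam--Tamm inequality \cite{MT}. When we say that $B-A$ is bounded, we mean that $B=A+V$ for a bounded operator $V$.

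\begin{lem}
\label{speed}
Let $A$ and $B$ be self-adjoint operators with $\|B-A\|\le\eta$, and let $x$ and $y$ be unit vectors. Then the function
$$
\f(t)=\arcsin\re\big(e^{\ri tA}x,e^{\ri tB}y\big)
$$
satisfies $|\f(t)-\f(s)|\le\eta|t-s|$ for all real $s$ and $t$.
\end{lem}

\Pf Put $w(t)=e^{-\ri tB}e^{\ri tA}x$. By Duhamel's formula,
$$
\|w(t)-w(s)\|\le\big\|e^{\ri(t-s)A}-e^{\ri(t-s)B}\big\|\le\eta|t-s|.
$$
The spherical distance $\varrho(u,v)=\arccos\re(u,v)=2\arcsin\frac12\|u-v\|$ is a metric on the unit sphere. Dividing the interval between $s$ and $t$ into $n$ equal parts, we obtain
$$
\varrho(w(s),w(t))\le2n\arcsin\frac{\eta|t-s|}{2n}\to\eta|t-s|,\qquad n\to\infty.
$$
Since $\f(t)=\pi/2-\varrho(w(t),y)$, the result follows. \bl

\section{\bf A nonlinear analogue of Bohr's inequality}
\label{Bohr}

Bohr's inequality \cite{Bo} says that if a trigonometric sum $g$ has no frequencies in $(-1,1)$ and $|g'|\le\eta$, then $|g|\le\pi\eta/2$. In the next theorem the condition on the frequencies is imposed on $\sin\f$, while the Lipschitz condition and the conclusion concern $\f$. We use the classical method of comparing with a sawtooth function and counting changes of sign; cf. \cite{Hor}.

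\begin{thm}
\label{bohr}
Let $N$ be a positive integer and let $0\le\eta<1$. Suppose that a function $\f:\R\to[-\pi/2,\pi/2]$ has period $2\pi N$, satisfies $|\f(t)-\f(s)|\le\eta|t-s|$, and
\begin{equation}
\label{ort}
\int_0^{2\pi N}\sin\f(t)\,e^{-\ri kt/N}\,dt=0,\qquad k\in\Z,\quad|k|<N.
\end{equation}
Then $|\f(t)|\le\pi\eta/2$ for all $t$.
\end{thm}

\Pf The hypotheses are preserved by translations and by a change of sign of $\f$. So it is enough to get a contradiction from the assumption $\f(0)>\pi\eta/2$. Choose $a\in(\eta,1)$ with $\f(0)>\pi a/2$. Let $\f_*$ be the $2\pi$-periodic function such that
$$
\f_*(t)=a\Big(\frac\pi2-|t|\Big),\qquad|t|\le\pi.
$$
We have $\f_*(t+\pi)=-\f_*(t)$. Hence $\sin\f_*$ is $2\pi$-periodic and has mean zero, and so \eqref{ort} also holds for $\f_*$.

Put $\psi=\f-\f_*$. Since $a>\eta$, the function $\psi$ is strictly increasing on each interval $[2j\pi,(2j+1)\pi]$ and strictly decreasing on each interval $[(2j-1)\pi,2j\pi]$. As $\psi(0)>0$, it is positive on $[-\pi,\pi]$. The rest of the period, $[\pi,2\pi N-\pi]$, consists of $2N-2$ intervals of strict monotonicity, and so it contains at most $2N-2$ zeros of $\psi$. Since $\psi$ is positive at both ends, it changes sign there at an even number of points $t_1,\dots,t_{2m}$, and $m\le N-1$. Put
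$$
p(t)=\prod_{j=1}^{2m}\sin\frac{t-t_j}{2N},
$$
where the empty product equals $1$. Then $p$ is a linear combination of the functions $e^{\ri kt/N}$ with $|k|\le m$. Therefore
$$
\int_0^{2\pi N}\big(\sin\f(t)-\sin\f_*(t)\big)\,p(t)\,dt=0.
$$
On the other hand, $\f$ and $\f_*$ take values in $[-\pi/2,\pi/2]$, and so $\sin\f-\sin\f_*$ has the sign of $\psi$. The function $p$ is positive at $0$ and changes sign on $[0,2\pi N]$ exactly at the points $t_j$. Thus the integrand is continuous, nonnegative, and positive at $0$. This is a contradiction. \bl

\section{\bf Products of spectral projections}
\label{Prod}

\begin{thm}
\label{sin}
Let $A$ and $B$ be self-adjoint operators, and let $\Delta_1$ and $\Delta_2$ be Borel subsets of $\R$ with $\dist(\Delta_1,\Delta_2)\ge d>0$. If $\|B-A\|\le d$, then
$$
\|E_A(\Delta_1)E_B(\Delta_2)\|\le\sin\frac{\pi\|B-A\|}{2d}.
$$
\end{thm}

\Pf We may assume that $d=1$ and $\|B-A\|<1$. Let $x\in\Range E_A(\Delta_1)$ and $y\in\Range E_B(\Delta_2)$ be unit vectors. We have to estimate $|(x,y)|$, and we may assume that $(x,y)\ge0$.

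For a positive integer $N$ put $A_N=N^{-1}\lfloor NA\rfloor$ and $B_N=N^{-1}\lfloor NB\rfloor$. Both $A-A_N$ and $B-B_N$ lie between $0$ and $N^{-1}I$. Hence
$$
\|B_N-A_N\|\le\eta_N,\qquad\text{where}\quad\eta_N=\|B-A\|+N^{-1},
$$
and $\eta_N<1$ for large $N$.

Put $I_j=[j/N,(j+1)/N)$, $x_j=E_A(I_j)x$ and $y_l=E_B(I_l)y$. If $x_j\ne0$ and $y_l\ne0$, then $I_j$ meets $\Delta_1$ and $I_l$ meets $\Delta_2$. This gives $(|j-l|+1)/N>1$, that is, $|j-l|\ge N$. We have
$$
\big(e^{\ri tA_N}x,e^{\ri tB_N}y\big)=\lim_{n\to\infty}\sum_{|j|,|l|\le n}(x_j,y_l)\,e^{\ri(j-l)t/N}
$$
uniformly in $t$. So the real part of this function has period $2\pi N$ and is orthogonal to $e^{\ri kt/N}$ for $|k|<N$. By Lemma \ref{speed}, its arcsine $\f$ is Lipschitz with constant $\eta_N$. Theorem \ref{bohr} now gives
$$
\arcsin\,(x,y)=\f(0)\le\frac{\pi\eta_N}2.
$$
Letting $N\to\infty$ completes the proof. \bl

{\bf Example.} Equality can hold for every value of $\eta=\|B-A\|/d$ in $[0,1]$. Let $A=-\ri\,d/dx$ in $L^2(\R/2\pi\Z)$. Let $\psi$ be the $2\pi$-periodic function with $\psi(x)=\eta(\pi/2-|x|)$ for $|x|\le\pi$, and let $V$ be multiplication by $\psi'$. Then
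$$
\|V\|=\eta,\qquad B=A+V=e^{-\ri\psi}Ae^{\ri\psi},\qquad\spec A=\spec B=\Z.
$$
Take $\s=2\Z$, $\Sigma=2\Z+1$ and $d=1$. Put $P=E_A(\s)$ and $Q=E_B(\s)=e^{-\ri\psi}Pe^{\ri\psi}$. The range of $P$ consists of the functions of period $\pi$. Since $\psi(x+\pi)=-\psi(x)$, we have $P^\perp(e^{\ri\psi}u)=\ri u\sin\psi$ for $u\in\Range P$. Therefore
\begin{equation}
\label{ex}
\|E_A(\s)E_B(\Sigma)\|=\|Q^\perp P\|=\|P^\perp e^{\ri\psi}P\|=\max|\sin\psi|=\sin\frac{\pi\eta}2.
\end{equation}

\medskip

{\bf Remark.} The operator modulus of continuity $\Omega_{f,\mathfrak F}(\delta)$ of \cite{AP1} is the supremum of $\|f(B)-f(A)\|$ over self-adjoint operators with spectra in $\mathfrak F$ and $\|B-A\|\le\delta$. Let $f$ be the characteristic function of $\s$ on $\mathfrak F=\s\cup\Sigma$. By Theorem \ref{sin} and \eqref{max}, $\Omega_{f,\mathfrak F}(\delta)\le\sin\frac{\pi\delta}{2d}$ for $\delta\le d$. For the sets in the example this is an equality.

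\section{\bf The subspace perturbation problem}
\label{SPP}

In this section and the next one, $A$ is a self-adjoint operator satisfying \eqref{gap} and $P=E_A(\s)$.

We compare $A$ with its reflection in the perturbed subspace. This device goes back to Davis and Kahan \cite{DK}. Seelmann \cite{Se1} combined it with the linear inequality \eqref{lin}.

\begin{lem}
\label{path}
Let $0\le\e<d/2$ and let $Q_t$, $0\le t\le1$, be a norm continuous family of orthogonal projections with $Q_0=P$. Put $S_t=2Q_t-I$ and suppose that $\|S_tAS_t-A\|\le2\e$ for all $t$. Then
$$
\|P-Q_1\|\le\sin\frac{\pi\e}{2d}.
$$
\end{lem}

\Pf The spectral projection of $S_tAS_t$ for $\Sigma$ is $S_tP^\perp S_t$. By Theorem \ref{sin},
\begin{equation}
\label{2th}
2\|PQ_tP^\perp\|=\|PS_tP^\perp S_t\|\le\sin\frac{\pi\e}d.
\end{equation}
Let $T$ be the restriction of $PQ_tP$ to $\Range P$, and put $\vartheta(t)=\arcsin\|Q_t^\perp P\|$. The least point of the spectrum of $T$ is $\cos^2\vartheta(t)$. Moreover, $T-T^2$ is the restriction of $(PQ_tP^\perp)(PQ_tP^\perp)^*$. It follows from \eqref{2th} that
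$$
\sin2\vartheta(t)\le2\|T-T^2\|^{1/2}\le\sin\frac{\pi\e}d<1.
$$
Thus the continuous function $\vartheta$ never takes the value $\pi/4$. Since $\vartheta(0)=0$, we have $\vartheta(1)<\pi/4$, and so $2\vartheta(1)\le\pi\e/d$.

Interchanging $\s$ and $\Sigma$ and replacing $Q_t$ with $Q_t^\perp$, we obtain the same estimate for $\arcsin\|Q_1P^\perp\|$. The result follows from \eqref{max}. \bl

\begin{thm}
\label{main}
Let $V$ be a self-adjoint operator with $\|V\|<d/2$, and let $Q$ be the spectral projection of $A+V$ for the open $d/2$-neighbourhood of $\s$. Then
$$
\|P-Q\|\le\sin\frac{\pi\|V\|}{2d}<\frac{\sqrt2}2.
$$
For every value of $\|V\|/d$ in $[0,1/2)$ there are $A$ and $V$ for which the first inequality is an equality.
\end{thm}

\Pf Put $\e=\|V\|$ and $B_t=A+tV$ for $0\le t\le1$. The spectrum of $B_t$ lies in the union of the closed $\e$-neighbourhoods of $\s$ and $\Sigma$, and these are at distance at least $d-2\e$. Let $Q_t$ be the spectral projection of $B_t$ for the first neighbourhood. By Theorem \ref{sin} and \eqref{max},
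$$
\|Q_t-Q_s\|\le\sin\frac{\pi\e|t-s|}{2(d-2\e)}
$$
if $|t-s|$ is small. So the family $Q_t$ is norm continuous.

The operator $S_t=2Q_t-I$ commutes with $B_t$. Hence it preserves $\Dom B_t=\Dom A$, and
$$
S_tAS_t=B_t-tS_tVS_t=A+t(V-S_tVS_t).
$$
Thus Lemma \ref{path} applies and gives the estimate. Its sharpness follows from \eqref{ex}. \bl

The condition $\|V\|<d/2$ cannot be relaxed. Indeed, for $A={\rm diag}(0,d)$ and $V={\rm diag}(d/2,-d/2)$ the two eigenvalues merge.

The situation is different if $V$ is self-adjoint and {\it off-diagonal}, that is, $PVP=P^\perp VP^\perp=0$. The following lemma is due to Kostrykin, Makarov and Motovilov \cite{KMM2}. We include a proof that covers unbounded $A$.

\begin{lem}
\label{encl}
Let $V$ be a bounded self-adjoint off-diagonal operator, and define $\delta\ge0$ by $\delta(\delta+d)=\|V\|^2$. Then $\spec(A+V)$ lies in the closed $\delta$-neighbourhood of $\spec A$.
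\end{lem}

\Pf Suppose that $\lambda\in\R$ and $r=\dist(\lambda,\spec A)>\delta$. Put $T=A+V-\lambda I$. For $x\in\Dom A$ write $x=x_++x_-$, where $x_+=E_A\big((\lambda,\infty)\big)x$. On each side of $\lambda$, one of the sets $\s$, $\Sigma$ is at distance at least $r$ from $\lambda$, and the other is at distance at least $r+d$. Since $V$ is off-diagonal and $r(r+d)>\|V\|^2$, there is $c>0$ such that $\pm(Tx_\pm,x_\pm)\ge c\|x_\pm\|^2$. Hence
$$
\re(Tx,x_+-x_-)=(Tx_+,x_+)-(Tx_-,x_-)\ge c\|x\|^2,
$$
and so the self-adjoint operator $T$ is invertible. \bl

\begin{cor}
Let $V$ be self-adjoint and off-diagonal, and let $Q$ be defined as in Theorem {\em\ref{main}}. If $\|V\|<\frac{3-\sqrt2}2\,d$, then $\|P-Q\|<1$.
\end{cor}

\Pf We may assume that $d=1$ and $\|V\|\ge1/2$. Write $\|V\|=a+b$ with $0<a<1/2$ and $0<b<1-\sqrt2/2$, and put $A_1=A+a\|V\|^{-1}V$. By Lemma \ref{encl}, $\spec A_1$ lies within a distance $\delta<(\sqrt2-1)/2$ of $\spec A$. So its two parts are at distance at least $1-2\delta>2b$.

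Thus Theorem \ref{main} applies both to the pair $\{A,A_1\}$ and to the pair $\{A_1,A+V\}$. The spectral projection of $A+V$ obtained in the second step is $Q$, because $\delta+b<1/2$. Both angles are less than $\pi/4$, and Lemma \ref{tri} gives the result. \bl

\section{\bf Dissipative and other nonself-adjoint perturbations}
\label{Diss}

Let $V$ now be an arbitrary bounded operator with $\e=\|V\|<d/2$, and let $B=A+V$. If both $\s$ and $\Sigma$ are unbounded, there is no Riesz projection in the usual sense, so we first define the spectral subspaces of $B$.

Fix $r\in(\e,d/2)$ and put $\mathscr O(\Delta)=\{z\in\C:\,\dist(z,\Delta)>r\}$. The sets $\mathscr O(\s)$ and $\mathscr O(\Sigma)$ cover $\C$. By the Neumann series,
\begin{equation}
\label{res}
\|(B-zI)^{-1}\|\le(r-\e)^{-1}\qquad\text{if}\quad\dist(z,\s\cup\Sigma)\ge r.
\end{equation}

\medskip

{\bf Definition.} Let $\Delta$ be $\s$ or $\Sigma$. The {\it spectral subspace} $\h_B(\Delta)$ consists of the vectors $x$ for which the function $(B-zI)^{-1}x$ extends from $\mathscr O(\s)\cap\mathscr O(\Sigma)$ to a bounded analytic function on $\mathscr O(\Delta)$.

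\medskip

These linear manifolds are invariant under the resolvent of $B$. If $x$ belongs to both, then $(B-zI)^{-1}x$ extends to a bounded entire function that tends to zero along the imaginary axis. By Liouville's theorem,
\begin{equation}
\label{cap}
\h_B(\s)\cap\h_B(\Sigma)=\{0\}.
\end{equation}
If $B$ is self-adjoint or bounded, these manifolds contain the usual spectral subspaces, and so by \eqref{cap} they coincide with them.

\begin{thm}
\label{nsa}
Let $V$ be a bounded operator with $\|V\|<d/2$, and put $\theta=\pi\|V\|/(2d)$. Then $\h_B(\s)$ and $\h_B(\Sigma)$ are the graphs of operators
$$
X:\Range P\to\Range P^\perp\qquad\text{and}\qquad Y:\Range P^\perp\to\Range P
$$
such that $\|X\|\le\tan\theta<1$ and $\|Y\|\le\tan\theta$. The whole space is the direct sum of these two subspaces, and the corresponding projections have norm at most $1/\cos2\theta$.
\end{thm}

\Pf Suppose first that $A$ is bounded. For $0\le t\le1$, let $\Pi_t$ be the Riesz projection of $A+tV$ for the part of its spectrum near $\s$. Let $Q_t$ be the orthogonal projection onto $\Range\Pi_t$. By \eqref{idem}, the family $Q_t$ is norm continuous, and $Q_0=P$.

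Since $\Range Q_t$ is invariant under $A+tV$, we have $Q_t^\perp AQ_t=-tQ_t^\perp VQ_t$. As $A$ is self-adjoint, this gives
$$
\|S_tAS_t-A\|=2\|Q_t^\perp AQ_t+Q_tAQ_t^\perp\|=2\|Q_t^\perp AQ_t\|\le2\e,
$$
where $S_t=2Q_t-I$. By Lemma \ref{path}, $\Range\Pi_1$ is the graph of an operator of norm at most $\tan\theta$. The same argument applies to $I-\Pi_t$.

Now let $A$ be arbitrary. Fix points $s_0\in\s$ and $s_1\in\Sigma$. Put $h_n(t)=t$ for $|t|\le n$. For $|t|>n$ put $h_n(t)=s_0$ if $t\in\s$ and $h_n(t)=s_1$ if $t\in\Sigma$. Let $B_n=h_n(A)+V$. The first part of the proof applies to $B_n$, with the same $P$ and $d$, and gives operators $X_n$ and $Y_n$. Passing to a subsequence, we may assume that they converge in the weak operator topology to operators $X$ and $Y$ of norm at most $\tan\theta$.

Let $u\in\Range P$. Put $x_n=u+X_nu$ and $x=u+Xu$. The function $f_n(z)=(B_n-zI)^{-1}x_n$ extends analytically to the complement of the closed $\e$-neighbourhood of $\s$ and vanishes at infinity. Estimate \eqref{res} holds for $B_n$ on the boundary of $\mathscr O(\s)$. By the maximum principle, $\|f_n\|\le2\|u\|/(r-\e)$ on $\mathscr O(\s)$. By Montel's theorem, a subsequence of $f_n$ converges weakly at each point to a bounded analytic function $f$ on $\mathscr O(\s)$.

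Let $z\in\mathscr O(\s)\cap\mathscr O(\Sigma)$. The resolvents of $h_n(A)$ at $\bar z$ converge strongly to the resolvent of $A$. Hence, by the Neumann series, $(B_n^*-\bar zI)^{-1}\to(B^*-\bar zI)^{-1}$ strongly. Since $x_n\to x$ weakly, we obtain $f(z)=(B-zI)^{-1}x$.

Thus the graph of $X$ is contained in $\h_B(\s)$. Similarly, the graph of $Y$ is contained in $\h_B(\Sigma)$. The operator
$\left(\begin{smallmatrix}I&Y\\X&I\end{smallmatrix}\right)$
is invertible, because $\|X\|<1$ and $\|Y\|<1$. So the sum of the two graphs is the whole space, and by \eqref{cap} both inclusions are equalities.

Finally, Lemma \ref{tri} shows that $|(x,y)|\le\sin2\theta\,\|x\|\,\|y\|$ for $x\in\h_B(\s)$ and $y\in\h_B(\Sigma)$. Hence $\|x+y\|\ge\cos2\theta\max\{\|x\|,\|y\|\}$. \bl

The existence of such a direct sum decomposition for $\|V\|<d/2$ is essentially due to Motovilov and Shkalikov \cite{MoS}. For off-diagonal $V$ with $V^*=-V$, the graph representation with $\|X\|<1$ was obtained in \cite{AMS} under the assumption $\|V\|<d/\pi$.

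\begin{cor}
Let $L=A+\ri D$, where $0\le D\le\gamma I$ and $\gamma<d$. Then the maximal dissipative operator $L$ has two complementary spectral subspaces whose maximal angles with $\Range P$ and $\Range P^\perp$, respectively, do not exceed $\pi\gamma/(4d)$.
\end{cor}

\Pf Apply Theorem \ref{nsa} to $L-\frac{\ri\gamma}2I=A+V$. Here $\|V\|\le\gamma/2$. \bl

The restriction $\gamma<d$ is sharp. For $A={\rm diag}(0,d)$ and $D=\frac d2\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, the operator $L$ is similar to a Jordan block.

\section{\bf Relatively bounded perturbations}
\label{Rel}

In this section $A$ is a self-adjoint operator such that $A\ge cI$ for some $c>0$. For a bounded operator $K$ with $\|K\|\le k<1$ we put
\begin{equation}
\label{form}
B=A^{1/2}(I+K)A^{1/2}
\end{equation}
on the natural domain. The operator $B$ is dissipative if $K$ is.

This is related to the perturbations of \cite{AP3} as follows. Let $L$ be a nonnegative self-adjoint operator, and suppose that $\|V(L+\ri I)^{-1}\|\le k$ and $\|V^*(L+\ri I)^{-1}\|\le k$. Put $A=L+I$. Then the Heinz--Kato inequality gives $|(Vx,y)|\le k\|A^{1/2}x\|\,\|A^{1/2}y\|$, and so $A+V$ has the form \eqref{form}.

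Suppose that $\spec A=\s\cup\Sigma$, where $\s$ and $\Sigma$ are nonempty and closed, $\s$ is bounded, and
$$
\max\{s/t,\,t/s\}\ge\rho>1,\qquad s\in\s,\quad t\in\Sigma.
$$
The formula
\begin{equation}
\label{rres}
(B-zI)^{-1}=A^{-1/2}(I-zA^{-1}+K)^{-1}A^{-1/2}
\end{equation}
shows that $\spec B$ lies in the union of the discs $\{z:\,|z-t|\le kt\}$, $t\in\spec A$. Put $\lambda=(1+k)/(1-k)$. If $\lambda<\rho$, the discs centred in $\s$ do not meet the discs centred in $\Sigma$. In this case we denote by $\Pi$ the Riesz projection of $B$ for the first union.

\begin{thm}
\label{rel}
Suppose that $\lambda<\rho$. Then the maximal angle between $\Range\Pi$ and $\Range E_A(\s)$, as well as the maximal angle between ${\rm Ker}\,\Pi$ and $\Range E_A(\Sigma)$, is at most
$$
\frac\pi4\cdot\frac{\log\lambda}{\log\rho}.
$$
\end{thm}

\Pf For $0\le t\le1$, define $B_t$ and $\Pi_t$ with $tK$ in place of $K$. Let $Q_t$ be the orthogonal projection onto $\Range\Pi_t$, and put $S_t=2Q_t-I$. By \eqref{rres} and \eqref{idem}, the family $Q_t$ is norm continuous. The range of $Q_t$ is contained in $\Dom B_t\subset\Dom A^{1/2}$ and is invariant under $B_t$.

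Let $u\in\Dom A^{1/2}$, and put $x=Q_tu$ and $y=u-x$. Then
$$
0=(B_tx,y)=\big((I+tK)A^{1/2}x,A^{1/2}y\big),
$$
and so $|(A^{1/2}x,A^{1/2}y)|\le k\|A^{1/2}x\|\,\|A^{1/2}y\|$. Put $q=\|A^{1/2}x\|^2+\|A^{1/2}y\|^2$. Both numbers $\|A^{1/2}(x\pm y)\|^2$ lie between $(1-k)q$ and $(1+k)q$. Hence $\|A^{1/2}S_tu\|^2\le\lambda\|A^{1/2}u\|^2$, that is, $\|A^{1/2}S_tA^{-1/2}\|^2\le\lambda$. Passing to the adjoint, we obtain $S_tA^{-1}S_t\le\lambda A^{-1}$.

For $R>0$ consider the bounded self-adjoint operator $A_R=\log(I+RA^{-1})$. We have
$$
S_t(I+RA^{-1})S_t\le\lambda(I+RA^{-1}).
$$
Since the logarithm is operator monotone, $S_tA_RS_t-A_R\le(\log\lambda)I$. Conjugation by $S_t$ changes the sign of the left-hand side. Therefore
$$
\|S_tA_RS_t-A_R\|\le\log\lambda.
$$

Let $d_R$ be the distance between the images of $\s$ and $\Sigma$ under the map $s\mapsto\log(1+R/s)$. This map is monotone and $\s$ is bounded, so $\liminf_{R\to\infty}d_R\ge\log\rho$. Applying Lemma \ref{path} to $A_R$ with $\e=\frac12\log\lambda$ and letting $R\to\infty$, we obtain the estimate for $\Range\Pi$.

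The estimate for ${\rm Ker}\,\Pi=(\Range\Pi^*)^\perp$ follows on replacing $K$ with $K^*$. \bl

The condition $\lambda<\rho$ is sharp. If $\lambda=\rho$, $A={\rm diag}(1,\rho)$ and $K={\rm diag}(k,-k)$, then $B$ is a multiple of the identity.

\section{\bf Eigenvalues of normal matrices}
\label{Norm}

Bhatia, Davis and McIntosh \cite{BDM} proved that the eigenvalues of two normal matrices can be paired within $c\|N_1-N_2\|$, where $c$ does not depend on the dimension. Their method is linear. It gives $c<2.91$ (see \cite{BDK}), and the best constant it can give is $2.903\ldots$ (see \cite{HB}). Holbrook \cite{Hol} showed that $c$ must be greater than $1$. We combine the method of \cite{BDM} with Lemma \ref{speed}.

\begin{thm}
\label{normal}
Let $N_1$ and $N_2$ be normal $n\times n$ matrices. Then their eigenvalues $\lambda_1,\dots,\lambda_n$ and $\mu_1,\dots,\mu_n$ can be numbered so that
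$$
\max_j|\lambda_j-\mu_j|\le1.92\,\|N_1-N_2\|.
$$
\end{thm}

We use the following function, which is taken from \cite{BDK}:
$$
\Phi(r)=\frac\pi4\int_{-1}^1\cos\frac{\pi s}2\,e^{-\ri rs}\,ds
=\frac\pi4\left(\frac{\sin(r+\pi/2)}{r+\pi/2}+\frac{\sin(r-\pi/2)}{r-\pi/2}\right).
$$
As usual, $J_0$ and $J_1=-J_0'$ are the Bessel functions.

\begin{lem}
\label{Phi}
The function $\Phi$ has the following properties:

{\em(a)} $\int_0^\infty|\Phi(r)|\,dr=\frac\pi2\int_0^\pi\frac{\sin u}u\,du<2.9091$;

{\em(b)} $\Phi(r)\ge1-\varkappa r^2$, where $\varkappa=\frac12-\frac4{\pi^2}<0.0948$;

{\em(c)} $\int_0^\infty\Phi(r)\,\rho J_1(\rho r)\,dr=1$ for every $\rho\ge1$.
\end{lem}

\Pf The function $\Phi$ is positive on $[0,\pi/2]$, and its integral there is $\frac\pi4\int_0^\pi\frac{\sin u}u\,du$. Moreover,
$$
\int_{\pi/2}^\infty|\Phi(r)|\,dr=\frac\pi4\int_0^\infty|\sin u|\Big(\frac1u-\frac1{u+\pi}\Big)du=\frac\pi4\int_0^\pi\frac{\sin u}u\,du.
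$$
Since $\int_0^\pi\frac{\sin u}u\,du=1.85193\ldots$, this proves (a).

The even probability density $\frac\pi4\cos\frac{\pi s}2$ on $[-1,1]$ has second moment $2\varkappa$. So (b) follows from the inequality $\cos rs\ge1-r^2s^2/2$.

To prove (c), we start from the Laplace transform
$$
\int_0^\infty e^{-pr}\rho J_1(\rho r)\,dr=1-\frac p{\sqrt{p^2+\rho^2}},\qquad\re p>0.
$$
We put $p=\tau+\ri s$, integrate in $s$ against the above density, and let $\tau\to0$. The left-hand side tends to the integral in (c). On the right, $|p^2+\rho^2|\ge1-s^2$, and so dominated convergence applies. The fraction tends to $\ri s(\rho^2-s^2)^{-1/2}$, which is odd in $s$. \bl

{\bf Proof of Theorem \ref{normal}.} Suppose that there is no such numbering. By Hall's marriage theorem, for some $m$ there are $m$ eigenvalues of $N_1$ and $n-m+1$ eigenvalues of $N_2$, counted with multiplicity, such that the distance between these two groups exceeds $1.92\,\|N_1-N_2\|$. After scaling, we may assume that this distance is $1$. Then $\|N_1-N_2\|\le\eta$, where $\eta=1/1.92$.

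The spans of the corresponding eigenvectors have a common unit vector $x$. Thus $x=\sum_jx_j=\sum_ly_l$, where $N_1x_j=\lambda_jx_j$, $N_2y_l=\mu_ly_l$, and $|\lambda_j-\mu_l|\ge1$ for all indices in these sums. Put
$$
A_\alpha=\re(e^{-\ri\alpha}N_1),\qquad B_\alpha=\re(e^{-\ri\alpha}N_2),\qquad g_\alpha(r)=\re\big(e^{\ri rA_\alpha}x,e^{\ri rB_\alpha}x\big).
$$
The average of $g_\alpha$ over $\alpha$ is
$$
G(r)=\frac1{2\pi}\int_0^{2\pi}g_\alpha(r)\,d\alpha=\sum_{j,l}\re(x_j,y_l)\,J_0\big(|\lambda_j-\mu_l|r\big).
$$
By Lemma \ref{Phi}(c),
$$
-\int_0^\infty\Phi(r)G'(r)\,dr=\sum_{j,l}\re(x_j,y_l)=1.
$$

We have $\|B_\alpha-A_\alpha\|\le\eta$. By Lemma \ref{speed}, the function $\arccos g_\alpha$ is Lipschitz with constant $\eta$, and it vanishes at $0$. Hence $|g_\alpha'(r)|\le\eta\sin\min\{\eta r,\pi/2\}$ for $r\ge0$, and the same bound holds for $|G'(r)|$. Using Lemma \ref{Phi}(b), we obtain
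\begin{align*}
1&\le\eta\int_0^\infty|\Phi(r)|\,dr-\eta\int_0^{\pi/(2\eta)}(1-\varkappa r^2)(1-\sin\eta r)\,dr\\
&=\eta\int_0^\infty|\Phi(r)|\,dr-\Big(\frac\pi2-1\Big)+\frac\varkappa{\eta^2}\Big(\frac{\pi^3}{24}-\pi+2\Big).
\end{align*}
Since $\pi^3/24-\pi+2<0.1504$, it follows that
$$
\frac\pi2\le\frac{2.9091}{1.92}+0.0948\cdot0.1504\cdot1.92^2<1.568.
$$
This is a contradiction. \bl

\begin{thebibliography}{KMM2}
\footnotesize

\bibitem[AM]{AM} S. Albeverio and A.K. Motovilov, {\it Sharpening the norm bound in the subspace perturbation theory}, Complex Anal. Oper. Theory {\bf7} (2013), 1389--1416.

\bibitem[AMS]{AMS} S. Albeverio, A.K. Motovilov and A.A. Shkalikov, {\it Bounds on variation of spectral subspaces under $J$-self-adjoint perturbations}, Integral Equations Operator Theory {\bf64} (2009), 455--486.

\bibitem[AP1]{AP1} A.B. Aleksandrov and V.V. Peller, {\it Estimates of operator moduli of continuity}, J. Funct. Anal. {\bf261} (2011), 2741--2796.

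\bibitem[AP2]{AP2} A.B. Aleksandrov and V.V. Peller, {\it Operator Lipschitz functions}, Russian Math. Surveys {\bf71} (2016), 605--702.

\bibitem[AP3]{AP3} A.B. Aleksandrov and V.V. Peller, {\it Functions of dissipative operators under relatively bounded and relatively trace class perturbations}, arXiv preprint, May 2025.

\bibitem[BDK]{BDK} R. Bhatia, C. Davis and P. Koosis, {\it An extremal problem in Fourier analysis with applications to operator theory}, J. Funct. Anal. {\bf82} (1989), 138--150.

\bibitem[BDM]{BDM} R. Bhatia, C. Davis and A. McIntosh, {\it Perturbation of spectral subspaces and solution of linear operator equations}, Linear Algebra Appl. {\bf52/53} (1983), 45--67.

\bibitem[Bo]{Bo} H. Bohr, {\it Ein allgemeiner Satz \"uber die Integration eines trigonometrischen Polynoms}, Prace Mat.-Fiz. {\bf43} (1935), 273--288.

\bibitem[Br]{Br} L.G. Brown, {\it The rectifiable metric on the set of closed subspaces of Hilbert space}, Trans. Amer. Math. Soc. {\bf337} (1993), 279--289.

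\bibitem[DK]{DK} C. Davis and W.M. Kahan, {\it The rotation of eigenvectors by a perturbation. III}, SIAM J. Numer. Anal. {\bf7} (1970), 1--46.

\bibitem[Hol]{Hol} J.A. Holbrook, {\it Spectral variation of normal matrices}, Linear Algebra Appl. {\bf174} (1992), 131--144.

\bibitem[H\"or]{Hor} L. H\"ormander, {\it A new proof and a generalization of an inequality of Bohr}, Math. Scand. {\bf2} (1954), 33--45.

\bibitem[HB]{HB} L. H\"ormander and B. Bernhardsson, {\it An extension of Bohr's inequality}, in: Boundary value problems for partial differential equations and applications, Masson, Paris, 1993, 179--194.

\bibitem[Ka]{Ka} T. Kato, {\it Perturbation theory for linear operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem[KMM1]{KMM1} V. Kostrykin, K.A. Makarov and A.K. Motovilov, {\it On a subspace perturbation problem}, Proc. Amer. Math. Soc. {\bf131} (2003), 3469--3476.

\bibitem[KMM2]{KMM2} V. Kostrykin, K.A. Makarov and A.K. Motovilov, {\it Perturbation of spectra and spectral subspaces}, Trans. Amer. Math. Soc. {\bf359} (2007), 77--89.

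\bibitem[MS]{MS} K.A. Makarov and A. Seelmann, {\it The length metric on the set of orthogonal projections and new estimates in the subspace perturbation problem}, J. Reine Angew. Math. {\bf708} (2015), 1--15.

\bibitem[MT]{MT} L. Mandelstam and I. Tamm, {\it The uncertainty relation between energy and time in non-relativistic quantum mechanics}, J. Phys. (USSR) {\bf9} (1945), 249--254.

\bibitem[Mc]{Mc} R. McEachin, {\it Closing the gap in a subspace perturbation bound}, Linear Algebra Appl. {\bf180} (1993), 7--15.

\bibitem[MoS]{MoS} A.K. Motovilov and A.A. Shkalikov, {\it Unconditional bases of subspaces related to non-self-adjoint perturbations of self-adjoint operators}, Eurasian Math. J. {\bf8} (2017), 119--127.

\bibitem[Se1]{Se1} A. Seelmann, {\it Notes on the $\sin2\Theta$ theorem}, Integral Equations Operator Theory {\bf79} (2014), 579--597.

\bibitem[Se2]{Se2} A. Seelmann, {\it Notes on the subspace perturbation problem for off-diagonal perturbations}, Proc. Amer. Math. Soc. {\bf144} (2016), 3825--3832.

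\bibitem[Se3]{Se3} A. Seelmann, {\it On an estimate in the subspace perturbation problem}, J. Anal. Math. {\bf135} (2018), 313--343.

\end{thebibliography}

\end{document}
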